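\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CPb}{\overline{CP^2}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Topologically but not smoothly reducible projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-12pt}
\begin{abstract}
We construct smooth projective planes in the four-sphere which have an unknotted summand topologically but not smoothly. This answers a question of Hughes, Kim, Miller and Nahm. Along the way we classify projective planes with dihedral knot group up to topological isotopy.
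\end{abstract}
\vspace{5pt}

A closed connected surface in $S^4$ is \emph{reducible} if it has an unknotted connected summand other than the sphere. For a smooth surface this has two meanings, since the splitting can be required to be smooth or allowed to be locally flat. The basic case is the projective plane, which is the subject of the following old conjecture.

\begin{conjecture}[Kinoshita conjecture, see {\cite[Remark 3.7]{KS}}]
Every projective plane in $S^4$ is reducible.
\end{conjecture}

Lidman and Piccirillo \cite{LP} obstructed reducibility using the fundamental group of the branched double cover, and found stably irreducible non-orientable surfaces of every even genus. Hughes, Kim, Miller and Nahm \cite{HKMN} then disproved the conjecture using the peripheral subgroup, and Bohm and Montague \cite{BM} found infinitely many exotic copies of that counterexample. All of these surfaces are irreducible for topological reasons. The introduction of \cite{HKMN} asks whether a smooth projective plane can be topologically but not smoothly reducible. We show that it can. Write $U$ for an unknotted projective plane and $K_d$ for the spin of the torus knot $T(2,d)$.

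\begin{maintheorem}
For every odd composite $d$ there is a smooth projective plane $P\subset S^4$ which is topologically isotopic to $K_d\# U$, but is not smoothly the connected sum of any $2$-knot and an unknotted projective plane.
\end{maintheorem}

In particular the smooth Kinoshita conjecture fails for a projective plane whose knot group has order $18$ and whose peripheral subgroup is $\Z/2$.

The proof has a smooth half and a topological half. Let $X=\Sigma_2(P)$ be the branched double cover, oriented to be negative definite, and let $\iota$ be the covering involution. The torsion subgroup $T$ of $H^2(X;\Z)$ has odd order. The spin$^c$ structures with $c_1^2=-1$ form two $T$-orbits, which $\iota$ exchanges; let $\mathcal S$ be one of them. We abbreviate positive scalar curvature to \emph{psc}.

\begin{theoremA}
Suppose that $X$ has an $\iota$-invariant psc metric. Then there is a function $\delta_P\colon\mathcal S\to\Z/2$, defined up to adding a constant, which is an invariant of the smooth pair $(S^4,P)$. If $P$ is smoothly reducible, then there is an $\s_0\in\mathcal S$ with $\delta_P(\s_0+\chi)=\delta_P(\s_0-\chi)$ for all $\chi\in T$.
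\end{theoremA}

\begin{theoremB}
Let $d\geq3$ be odd. Any smooth projective plane in $S^4$ whose knot group is dihedral of order $2d$ is topologically isotopic to $K_d\#U$, where $U$ has the same normal Euler number.
\end{theoremB}

The same arguments give examples of every non-orientable genus, and some very simple exotic pairs. Let $\tau^kJ$ denote the $k$-twist spin of a knot $J$.

\begin{corollary}
\textup{(1)} For every $\ell\geq1$ there is a smoothly irreducible surface in $S^4$, of non-orientable genus $\ell$ and normal Euler number $\pm2\ell$, which is topologically the sum of a $2$-knot and an unknotted surface.

\textup{(2)} If $J$ is a nontrivial $2$-bridge knot, then $\tau^0J\#U$ and $\tau^2J\#U$ are topologically isotopic but not smoothly equivalent.
\end{corollary}

The surfaces in (2) become smoothly equivalent after adding one trivial handle, by work of Satoh; see \cite{Longo}.

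The function $\delta_P$ compares the signs of the real Seiberg--Witten degree in different spin$^c$ structures. Miyazawa \cite{Miyazawa}, building on \cite{TW}, introduced this degree and used its absolute value to detect exotic projective planes, all of them reducible; see also \cite{Baraglia}. In our examples the absolute value is always $1$. Theorem B extends Lawson's theorem for the group $\Z/2$ \cite{Lawson,COP}. Its proof follows the strategy of stable classification and cancellation due to Kreck and Hambleton--Kreck \cite{Kreck,HK}. Their cancellation theorem needs an $S^2\times S^2$ summand, which our exteriors lack, so we prove a substitute. Our examples are a variant of Price and Roseman's spinning by an orientation-reversing symmetry \cite{PR}, with the symmetry replaced by a concordance. Since $\delta_P$ needs torsion, we do not learn whether a topologically unknotted projective plane can be smoothly irreducible.

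We begin by building the examples and proving the Main Theorem, granting Theorems A and B and one formula. A warm-up proposition then isolates all the gauge theory that we use. After it we prove Theorem A, the formula, and Theorem B, in that order. The Corollary comes last.

\begin{proof}[Proof of the Main Theorem]
Write $d=nm$ with $n,m\geq3$, and let $\mu_k$ be the group of $k$th roots of unity. We build the double cover first and then identify its quotient.

\step{A cobordism between lens spaces.}
Let $\Gamma=\mu_d$ act on the simply connected complex surface $M=\{uv=z^m-1\}\subset\C^3$ by
\[
\zeta\cdot(u,v,z)=(\zeta u,\zeta^{-1}v,\zeta^nz),
\]
and let $\iota$ be complex conjugation. (The quotient is a partial smoothing of a singularity of class T \cite{KSB}.) The action is free away from the $m$ points $(0,0,\omega)$, $\omega\in\mu_m$, which form one orbit. Away from these points, the map
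\[
M\to\C\times\R,\qquad (u,v,z)\mapsto(z,|u|^2-|v|^2)
\]
is a principal bundle for the circle action $(\lambda u,\lambda^{-1}v,z)$. Let $B\subset\C\times\R$ be a large round ball with small balls about the points $(\omega,0)$ removed. Let $\widetilde Z$ be its preimage and put $Z=\widetilde Z/\Gamma$, so that $\pi_1(Z)=\Gamma$.

The inner boundary of $Z$ is $Y_-=S^3/\mu_n$. To identify the outer boundary, deform $M$ to the cone $\{uv=z^m\}$, which is parametrized by $(a^m,b^m,ab)$. This gives
\[
Y_+=S^3/\mu_{md},\qquad \xi\cdot(a,b)=(\xi a,\xi^{d-1}b),
\]
with $\iota$ acting by complex conjugation. The map $\pi_1(Y_+)\to\Gamma$ is $\xi\mapsto\xi^m$.

Since $d$ is odd, the fixed set of $\iota$ in $Z$ is the injective image of the real points of $\widetilde Z$. This is an annulus running from $Y_-$ to $Y_+$. We claim that $Z/\iota\cong S^3\times[0,1]$. Cut $Z$ along $\{\operatorname{Re}z^m=\frac12\}$, which is a solid torus on which $\iota$ is a strong inversion. One side is a collar of $Y_-$. The other is a tubular neighborhood of the circle $\{z=0,\ |u|=|v|\}/\Gamma$, which $\iota$ reflects. The quotients of the two sides are $S^3\times[0,1]$ and $B^4$, and they meet in a $3$-ball, proving the claim. The same decomposition shows that $Z$ is a rational homology cobordism. When $n=m=3$, the branch set is a concordance from the trefoil to $8_{11}$.

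Next, $Z$ has an invariant psc metric which is a product near the boundary and is round on $Y_+$. Indeed, $B$ is $S^3$ minus $m+1$ balls, so it has a psc metric with round cylindrical ends which is invariant under our rotations and reflection \cite{GL}. Choose a compatible connection on $\widetilde Z\to B$, pulled back from the boundary near the boundary and standard over the outer sphere. The resulting bundle metric is psc once the fibers are short. It restricts to a Berger metric on $Y_+$, which we change slowly to the round metric along a collar, through psc Berger metrics.

\step{The projective plane.}
The isometry $h(a,b)=(-a,b)$ of $Y_+$ commutes with $\iota$ and reflects its fixed circle. Let $W=Z\cup-Z$, glued by the identity on $Y_-$ and by $h$ on $Y_+$. Then $W/\iota\cong S^1\times S^3$ by Cerf's theorem, and the fixed set is a Klein bottle. In the fixed annulus of $Z$, choose an arc from $Y_-$ to a fixed point of $h$. Its double $\gamma$ is a one-sided curve on the Klein bottle, and it generates $\pi_1(W/\iota)$.

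The circle $RP^1$ is likewise one-sided in the fixed set $RP^2$ of complex conjugation on $\CPb$. So the two circles have equivariantly isomorphic normal bundles, and we can form
\[
X=(W\setminus\nu\gamma)\cup(\CPb\setminus\nu RP^1).
\]
The quotient $X/\iota$ is $(S^1\times B^3)\cup(D^2\times S^2)$, which is the standard $S^4$ for any gluing. The branch set $P$ is the union of a M\"obius band and a disk, so it is a projective plane. The circles have codimension three, so the equivariant Gromov--Lawson construction \cite{GL,BB} gives $X$ an invariant psc metric with a product neck.

By van Kampen's theorem $\pi_1(X)=\pi_1(W)/\langle\!\langle\gamma\rangle\!\rangle=\Gamma$, since $\pi_1(Y_+)\to\Gamma$ is onto and $h$ acts trivially on $\pi_1(Y_+)$. The involution acts on $\Gamma$ by inversion. A meridian of $P$ has order two, because it already does in the quotient of the second piece, where the complement of the branch set is homotopy equivalent to $S^4\setminus U$. Hence the knot group is $\Gamma\rtimes\Z/2$, which is dihedral. By Theorem B, $P$ is topologically isotopic to $K_d\#U$.

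\step{Irreducibility.}
We will prove below that, for a suitable identification of $\mathcal S$ with $\Z/d$,
\begin{equation}\label{eq:formula}
\delta_P(k)\equiv\mathrm{const}+\frac1d\sum_{\zeta\in\mu_d\setminus1}\zeta^kc(\zeta)\pmod 2,
\end{equation}
where
\[
c(\zeta)=\frac1{2m}\sum_{\xi^m=\zeta}\left(\frac1{(1-\xi)(1-\xi^{d-1})}-\frac1{(1+\xi)(1-\xi^{d-1})}\right).
\]
To evaluate $c$, expand in power series to get the identity
\[
\frac1m\sum_{\omega\in\mu_m}\frac1{(1-\omega\alpha)(1-\omega^{-1}\beta)}=\frac{1+\alpha\beta+\dots+(\alpha\beta)^{m-1}}{(1-\alpha^m)(1-\beta^m)},
\]
and apply it to $(\alpha,\beta)=(\pm\xi,\xi^{d-1})$. The result is
\[
c(\zeta)=\frac{-1}{(1+\zeta^n)(1+\zeta)(1-\zeta^{-1})}\ \text{ if }\zeta^n\neq1,\qquad
c(\zeta)=\frac{\frac{m-1}2+\frac{m+1}2\zeta}{(1-\zeta^2)(1-\zeta^{-1})}\ \text{ if }\zeta^n=1.
\]
Fix a prime of $\Z[\mu_d]$ over $2$. Every $c(\zeta)$ is a unit at this prime, since exactly one of $\frac{m\pm1}2$ is odd. In particular the sum in \eqref{eq:formula}, which is rational by Galois invariance, has odd denominator. Modulo the prime,
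\begin{equation}\label{eq:ratio}
c(\zeta^{-1})\equiv\zeta^nc(\zeta)\ \text{ if }\zeta^n\ne1,\qquad c(\zeta^{-1})\equiv\zeta^{\pm1}c(\zeta)\ \text{ if }\zeta^n=1.
\end{equation}

If $P$ were smoothly reducible, Theorem A would give $k_0$ with $\delta_P(k_0-k)=\delta_P(k)$ for all $k$. By Fourier inversion, $c(\zeta^{-1})\equiv\zeta^{k_0}c(\zeta)$ for all $\zeta\neq1$. Roots of unity of odd order remain distinct modulo the prime. So taking $\zeta$ of order $d$ in \eqref{eq:ratio} gives $k_0\equiv n \pmod d$, and taking $\zeta$ of order $n$ gives $k_0\equiv\pm1\pmod n$. This is a contradiction.
\end{proof}

For $d=9$, the function \eqref{eq:formula} is up to a constant the indicator function of $\{2,4,5,6\}\subset\Z/9$, a set which no reflection preserves.

We now set up the definition of $\delta_P$. Consider a path $F_r$, $0\le r\le1$, of index zero Fredholm operators between real Hilbert spaces, with $F_0$ and $F_1$ invertible. Choose a path of isomorphisms $G_r$ with $G_rF_r-1$ compact. The \emph{parity} of the path is $0$ if the Leray--Schauder signs of $G_0F_0$ and $G_1F_1$ agree, and $1$ otherwise \cite{FP}. Equivalently, it records whether the canonical orientations of $\det F_0$ and $\det F_1$ agree along the path. Parity is homotopy invariant, and additive under concatenation and direct sum. For self-adjoint operators it is the spectral flow mod $2$.

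Let $X$ be any closed connected oriented $4$-manifold with an involution $\iota$ whose fixed set is a nonempty surface. Assume that $b^+(X)=0$ and that $\iota$ acts trivially on $H^1(X;\R)$. A \emph{Real} structure on a bundle is an antilinear involution covering $\iota$; on a spin$^c$ structure it must respect Clifford multiplication. If $H^1(X;\R)=0$, every $\s$ with $\iota^*\s\cong\bar\s$ has a Real structure, unique up to isomorphism \cite[Section 2]{Miyazawa}, \cite{Baraglia}. This applies to all spin$^c$ structures on the double cover of a connected surface in $S^4$, where $H^2$ has no $2$-torsion and $\iota^*=-1$ on $H^2$ by the transfer. From now on all metrics are invariant, all connections are Real, and all operators act on Real sections.

Fix a Real spin$^c$ structure $\s$ with $c_1^2=\sigma(X)$, so that its Dirac operator $D$ has index zero. For a psc metric, call a connection on $\det\s$ \emph{admissible} if the curvature term in the Weitzenb\"ock formula is positive on positive spinors. Then $D$ is invertible. Admissible connections form a convex set. It contains the connections with harmonic curvature, since these are anti-self-dual.

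Here is the warm-up.

\begin{proposition}
Take a path of metrics and connections whose two ends consist of a psc metric and an admissible connection. Then the associated path $D_r$ of Dirac operators has parity zero.
\end{proposition}

\begin{proof}
After a homotopy, all the connections have harmonic curvature. Consider the Seiberg--Witten maps
\[
F_r(a,\phi)=\big(d^*a,\ d^+a-q(\phi),\ D_r\phi+\tfrac12a\cdot\phi\big)
\]
from $L^2_3$ to $L^2_2$, where $\phi$ is Real and the imaginary forms are $\iota$-anti-invariant. On such forms $d^*\oplus d^+$ is an isomorphism, by our assumptions on $X$. The nonlinear terms are compact. So after composing with a path of isomorphisms, $F_r$ is a compact perturbation of the identity. Its zeros are bounded uniformly in $r$ by the usual compactness theorem. Its Leray--Schauder degree on a large ball is therefore independent of $r$. For $r=0,1$ the Weitzenb\"ock formula shows that the only zero is the origin. The degree is then the sign of the linearization there. Hence $(d^*\oplus d^+)\oplus D_r$ has parity zero, and so does $D_r$.
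\end{proof}

Suppose now that $X$ has a psc metric. Let $\chi$ be a character of $\pi_1(X)$ of odd order $e$ which $\iota$ inverts, based at a fixed point. It defines a flat Real line bundle $L_\chi$. The class $y=[L_\chi]-1\in KR(X)$ has rank zero, so it is nilpotent. From $(1+y)^e=1$ we see that $ey$ is a multiple of $y^2$, so a power of $e$ kills $y$. We can therefore choose an isomorphism of Real Hermitian bundles
\begin{equation}\label{eq:triv}
L_\chi^{\oplus N}\oplus\underline{\C}^{N'}\cong\underline{\C}^{N+N'},\qquad N\text{ odd}.
\end{equation}
Let $\nabla_r$ be the straight path from the trivial connection on the right to the flat connection on the left. Define $f_\chi(\s)\in\Z/2$ to be the parity of the Dirac operator of $\s$, with an admissible connection, coupled to $\nabla_r$. The ends of this path are sums of Dirac operators for $\s$ and $\s+\chi$, so they are invertible.

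\begin{lemma}\label{lem:welldef}
The number $f_\chi(\s)$ does not depend on the psc metric or the admissible connection. Changing \eqref{eq:triv} changes $f_\chi(\s+\chi')$ by an amount which is the same for all such characters $\chi'$.
\end{lemma}

\begin{proof}
A path of metrics and connections, together with $\nabla_r$, gives a square of operators. Two opposite sides compute the two values of $f_\chi(\s)$. The other two have parity zero by the Proposition, applied to $\s$ and $\s+\chi$.

Adding trivial summands to \eqref{eq:triv}, or taking an odd number of copies of it, does not change $f_\chi$. So we may compare two choices with the same $N$ and $N'$. The two paths then close up to a Real bundle $V$ on $X\times S^1$. The difference of their parities is $w_1$ of the index, in $KO(S^1)$, of the Dirac operator coupled to $V$. This is a homomorphism $KR(X\times S^1)\to\Z/2$ evaluated on $V$. It takes the same value on $V\otimes L_{\chi'}$, because $[L_{\chi'}]-1$ has odd order.
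\end{proof}

\begin{proof}[Proof of Theorem A]
Identify $T$ with the character group of $\pi_1(X)$, and define
\[
\delta_P(\s)=\sum_{\chi\in T}f_\chi(\s).
\]
By Lemma \ref{lem:welldef}, this function on $\mathcal S$ is well defined up to a constant, and is natural under equivariant diffeomorphisms.

Suppose that $P=K\#U$ smoothly, so that $X=\Sigma_2(K)\#\CPb$ equivariantly. On the neck $S^3\times[0,1]$ the involution is $(z_1,z_2)\mapsto(z_1,-z_2)$. Define a diffeomorphism $\Phi$ to be the identity on the $\CPb$ side, $\iota$ on the $\Sigma_2(K)$ side, and $(z_1,z_2,r)\mapsto(z_1,e^{\pi ir}z_2,r)$ on the neck. It commutes with $\iota$. It acts by $+1$ on $H^2(\CPb)$ and by $-1$ on $H^2(\Sigma_2(K))=T$. Let $\s_0\in\mathcal S$ restrict to the spin structure on $\Sigma_2(K)$. Then $\Phi^*(\s_0+\chi)=\s_0-\chi$. By naturality $\delta_P(\s_0+\chi)-\delta_P(\s_0-\chi)$ is constant, and it vanishes at $\chi=0$.
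\end{proof}

To compute $f_\chi$ we cut along a hypersurface. Write $X=X_1\cup_YX_2$, with $X_j$ invariant. Assume that the metric and all connections are products near $Y$, and that the admissible connection is flat near $Y$.

The last condition can be arranged if $c_1(\s)|_Y$ is torsion and $\iota$ acts trivially on $H^1(Y;\R)$. Indeed, attach a cylindrical end to $X_j$. Then $c_1$ is represented by an $L^2$ harmonic form, which is anti-self-dual and decays exponentially \cite{APS}. Cutting it off far along the end gives an admissible connection which is flat beyond that point. The two sides match, since flat Real connections on $\det\s|_Y$ are unique up to gauge.

Let $D_r$ be the coupled Dirac operator, and let $B_r$ be its tangential operator, acting on the space $H$ of Real $L^2$ sections over $Y$. Let $H_r^\pm$ be the positive and negative spectral subspaces of $B_r$. Let $\Lambda_j(r)\subset H$ be the closure of the space of boundary values of solutions on $X_j$. We use the following standard facts \cite{BW,Nicolaescu}. The projections onto $\Lambda_1(r)$ and $\Lambda_2(r)$ are norm continuous in $r$. With a suitable sign convention, they differ by compact operators from the projections onto $H_r^+$ and $H_r^-$. Finally, $D_r$ has the same parity as the addition map $\Lambda_1(r)\oplus\Lambda_2(r)\to H$. (Both arise from $(\phi_1,\phi_2)\mapsto(D_r\phi_1,D_r\phi_2,\phi_1|_Y-\phi_2|_Y)$ by restricting to the kernel of a surjective component.)

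Let $r$ be $0$ or $1$. Then $B_r$ is invertible, and the Weitzenb\"ock formula on $X_j$ with a cylindrical end gives $\Lambda_1\cap H^-=0=\Lambda_2\cap H^+$. The indices of these two pairs add up to zero, so both vanish. Thus $\Lambda_1$ and $\Lambda_2$ are graphs over $H^+$ and $H^-$. Lengthening the collar of $X_j$ by $\ell$ multiplies the operator being graphed by $e^{-\ell|B_r|}$ on both sides. As $\ell\to\infty$, therefore, $\Lambda_1\to H^+$ and $\Lambda_2\to H^-$. The two spaces stay complementary throughout, because the connection stays admissible.

\begin{lemma}\label{lem:excision}
If $\nabla_r$ is the trivial connection on $X_2$ for all $r$, then the parity of $D_r$ depends only on the data on $X_1$.
\end{lemma}

\begin{proof}
Here $\Lambda_2$ and $H^-$ do not depend on $r$. Stretching the collar of $X_2$ is a homotopy, with invertible ends, from the path of pairs $(\Lambda_1(r),\Lambda_2)$ to the path $(\Lambda_1(r),H^-)$.
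\end{proof}

\begin{lemma}\label{lem:double}
Suppose that $X=X_1\cup_h-X_1$ is a twisted double and that the connection on $\det\s$ is flat. Suppose that all the data on $X$ are obtained by doubling, using an isometric involution $h$ of $\partial X_1$ and a lift $\hat h$ to the spinors. Assume that $\hat h^2=1$, and that $\hat h$ commutes with the Real structure and with every $B_r$. Then the parity of $D_r$ is the spectral flow of $B_r$ on the $(-1)$-eigenspace of $\hat h$, mod $2$.
\end{lemma}

\begin{proof}
Let $\Pi_r$ be the orthogonal projection onto $\Lambda_1(r)$. For the untwisted double we would have $\Lambda_2=\Lambda_1^\perp$ \cite[Chapter 12]{BW}. So our pair is $(\hat h\Lambda_1,\Lambda_1^\perp)$. Its parity is that of the self-adjoint operators
\[
C_r=\Pi_r\hat h\Pi_r+(1-\Pi_r),
\]
which is their spectral flow mod $2$. Extend the path at both ends by stretching the two collars, so that $\Lambda_1=H^+$ at the ends. The negative spectral projection of $C_r$ agrees, modulo compact operators, with the projection onto $H_r^+\cap\ker(\hat h+1)$. At the ends they agree exactly. Spectral flow depends only on the path of projections modulo compact operators and on the projections at the ends \cite{Phillips}, so the lemma follows.
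\end{proof}

\begin{proof}[Proof of formula \eqref{eq:formula}]
The complex surface $Z$ has a canonical Real spin$^c$ structure, with a flat connection on its determinant. On $Y_+$ it is the structure induced from $\C^2$, so $h\in U(2)$ acts on it by an involution $\hat h$. Set $\hat h=1$ on $Y_-$, and double to get a Real spin$^c$ structure $\s_W$ on $W$. Note that $b_2(W)=0$ and that $\iota$ acts trivially on $H^1(W;\R)$.

There are two Real spin$^c$ structures on $\nu\gamma$, differing by the M\"obius bundle on $\gamma$. The two structures on $\CPb$ with $c_1^2=-1$ differ by the hyperplane bundle, whose real part on $RP^1$ is the M\"obius bundle. So one of them glues to $\s_W$, giving a structure $\s_X$ with $c_1^2=-1$. Identify $k\in\Z/d$ with the character $\zeta\mapsto\zeta^k$ of $\Gamma$, and identify $\mathcal S$ with $\Z/d$ using $\s_X$.

Form a quotient of $Z$ by dividing $Y_+$ by $h$ and collapsing an invariant neighborhood of the arc that defines $\gamma$. This is a finite complex with an involution, and its fundamental group is $\Gamma$. Both $W$ and $X$ map to it. For each $l\in\Z/d$, choose \eqref{eq:triv} for $L_l$ on this complex and pull it back. After smoothing, $\nabla_r$ is a double, is an $h$-invariant product near $\partial Z$, and is trivial near $\gamma$ and on the $\CPb$ side. The Gromov--Lawson construction gives $W$ a psc metric which agrees with that of $X$ outside $\nu\gamma$. So Lemma \ref{lem:excision} gives
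\[
f_l(\s_X+k)=f_l(\s_W+k).
\]
By Lemma \ref{lem:welldef}, we may compute the right side with the doubled metric on $W$. By Lemma \ref{lem:double}, it is the spectral flow on the $(-1)$-eigenspace of $\hat h$ over $Y_+$. Spectral flow on Real sections equals the complex spectral flow on all sections.

Pull back to $S^3$, where $G=\mu_{md}\times\langle h\rangle$ acts, and regard $k$ and $l$ as characters of $G$ which are trivial on $h$. The spectral flow for the canonical structure coupled to $\nabla_r$ is a virtual character $\mathrm{sf}$ of $G$. Every $g=\mathrm{diag}(\alpha,\beta)\in G$ other than $1$ and $h$ has no fixed points. For such $g$, the equivariant index theorem \cite{Donnelly} has no local term, so $\mathrm{sf}(g)$ is the change in the equivariant invariant $\eta_g/2$. For the round sphere this invariant is $\pm\big((1-\alpha)(1-\beta)\big)^{-1}$ \cite{APS,Donnelly}. Therefore
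\begin{equation}\label{eq:sf}
\mathrm{sf}(g)=\pm\frac{N\,(l(g)-1)}{(1-\alpha)(1-\beta)},
\end{equation}
with a sign independent of $g$. (Other conventions invert $g$ in the denominator, which only replaces $k$ by $-k$ in the answer.) The spectral flow that we want is the multiplicity
\[
\frac1{2md}\sum_{\xi\in\mu_{md}}\xi^{mk}\big(\mathrm{sf}(\xi)-\mathrm{sf}(h\xi)\big).
\]
The terms with $\xi^m=1$ do not depend on $k$. Write $\delta(k)=\frac1d\sum_{\zeta\ne1}\zeta^kc(\zeta)$. By \eqref{eq:sf}, the other terms add up to $\pm N(\delta(k+l)-\delta(k))$. Since $N$ is odd,
\[
f_l(\s_X+k)\equiv\mathrm{const}+\delta(k+l)-\delta(k)\pmod2 .
\]
Summing over the odd number of values of $l$ gives \eqref{eq:formula}.
\end{proof}

We turn to the topological half. Let $G=\langle t,x\mid t^d,\ x^2,\ xtx=t^{-1}\rangle$ and $\Lambda=\Z G$. Let $A=\Z[t]/(t^d-1)\subset\Lambda$, and write a bar for the involution $g\mapsto g^{-1}$. For $\alpha=\alpha_0+\alpha_1x$ with $\alpha_i\in A$, put
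\[
\alpha^\sharp=\bar\alpha_0-\alpha_1x,\qquad\Nrd\alpha=\alpha\alpha^\sharp=\alpha_0\bar\alpha_0-\alpha_1\bar\alpha_1 .
\]
The map $\sharp$ is an anti-automorphism of $\Lambda$. Let $\mathcal J=(t-1)\Lambda$, so that $\Lambda/\mathcal J=\Z[\Z/2]$. We view $A$ as the permutation module $\Z[G/\langle x\rangle]$, on which $x$ acts by the bar. It has the submodule $I=(t-1)A$ and the dual quotient $I^*=A/(\sum t^i)$.

\begin{proof}[Proof of Theorem B]
Let $E$ and $E'$ be the exteriors of $K_d\#U$ and of the given projective plane. Both are spin rational homology balls with fundamental group $G$. We will extend an orientation-preserving isomorphism of normal disk bundles to a homeomorphism $E'\to E$. This is enough, because orientation-preserving homeomorphisms of $S^4$ are isotopic to the identity \cite[Section 8.1]{FQ}. After mirroring, we may assume that the double covers are negative definite.

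\step{A stable diffeomorphism.}
The normal circle bundle $Q$ is the manifold of triples $(l_1,l_2,l_3)$ of orthogonal lines in $\R^3$, fibered by $l_1$. Its fundamental group has order $8$, so its image in $G$ has order $2$. The map $\pi_1(Q)\to G$ is thus determined, up to conjugacy, by a class in $H^1(Q;\Z/2)$ which is nonzero on the fiber. The two such classes are $w_1(l_2)$ and $w_1(l_3)$, and the fiberwise antipodal map exchanges them. So we can choose the bundle isomorphism to respect the maps to $G$.

Of the four spin structures on $Q$, one extends over the $D_4$ plumbing and has nonzero Rokhlin invariant. It extends over no rational homology ball. Two others extend over the disk bundle, and they agree on the fiber. Two extend over $E$, and they differ on the fiber. So the fourth structure extends over $E$, and likewise over $E'$. Thus $E\cup-E'$ defines a class in $\Omega_4^{\mathrm{Spin}}(BG)$. This group is detected by the signature, since $\widetilde\Omega_4^{\mathrm{Spin}}(B\Z/2)=0$ and $H_4(G;\Z)=0$. Our class therefore vanishes. By \cite[Theorem 2]{Kreck}, for some $k$ the boundary identification extends to a diffeomorphism
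\[
E'\#k(S^2\times S^2)\cong V:=E\#k(S^2\times S^2).
\]
We show that if such a homeomorphism exists for $k\geq1$, then one exists for $k-1$.

\step{Surgery on isotropic classes.}
Let $\lambda$ be the $\Lambda$-valued intersection form on $\pi_2(V)$. Call $v\in\pi_2(V)$ \emph{good} if $\lambda(v,v)=0$ and $\lambda(v,v')=1$ for some $v'$. Since $V$ is spin, every class has a framed immersed representative, and its self-intersection is determined by $\lambda$. As $G$ is finite, the sphere embedding theorem \cite{FQ,PRT} represents a good class by a framed locally flat sphere with a geometrically dual immersed sphere. Let $V_v$ be the result of surgery on such a sphere. It has fundamental group $G$.

Suppose that $v,v'$ are good and that $\lambda(v,v')$ is a unit with trivial Whitehead torsion. Attach $3$-handles to the two ends of $V\times[0,1]$ along these spheres. This gives an $s$-cobordism rel boundary, so $V_v\cong V_{v'}$ rel boundary \cite[Theorem 7.1A]{FQ}.

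Let $a,b$ be the standard classes in the last $S^2\times S^2$ summand, and let $\mathcal N$ be their orthogonal complement. Write $v=\alpha a+\beta b+w$ with $w\in\mathcal N$. Given $u\in\mathcal N$ and $c\in\Lambda$ with $c+\bar c=-\lambda(u,u)$, we have the Eichler transvections
\begin{align*}
\text{$a$-move:}&\quad(\alpha,\beta,w)\mapsto(\alpha+\beta c-\lambda(w,u),\ \beta,\ w+\beta u),\\
\text{$b$-move:}&\quad(\alpha,\beta,w)\mapsto(\alpha,\ \beta+\alpha c-\lambda(w,u),\ w+\alpha u).
\end{align*}
They are isometries fixing $a$ and $b$ respectively. A suitable $c$ exists for every $u$, since $\lambda$ is even. Let $\Theta$ be a product of moves and of the swap $a\leftrightarrow b$. Then $\lambda(\Theta a,\Theta b)=1$, and multiplying $\Theta$ on the right by one more generator leaves one of $\Theta a$, $\Theta b$ in the pair. By induction, $V_{\Theta a}\cong V_{\Theta b}\cong E\#(k-1)(S^2\times S^2)$.

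Now let $v$ be the class of a standard sphere from the decomposition involving $E'$, so that $V_v\cong E'\#(k-1)(S^2\times S^2)$. By Lemma \ref{lem:cancel} below, after multiplying $v$ by an element of $\pm G$, there is a $\Theta$ for which $\alpha=\lambda(\Theta v,b)$ satisfies $\alpha\equiv1 \bmod\mathcal J$ and $\Nrd\alpha=1$. Then $\alpha$ is a unit with reduced norm $1$ in each simple factor of $\Q G$. It lies in $SK_1(\Z G)$, which vanishes for dihedral groups \cite{Magurn}. Since $\lambda(v,\Theta^{-1}b)=\alpha$, we conclude that $V_v\cong V_{\Theta^{-1}b}\cong E\#(k-1)(S^2\times S^2)$.
\end{proof}

For the lemma we need to know $\pi_2(E)$. The universal cover of $\Sigma_2(K_d)$ is $\partial(\Omega\times D^2)$, where $\Omega$ is $S^3$ minus $d$ balls, permuted as $G/\langle x\rangle$. Its second homology is $H_1(\Omega,\partial\Omega)\oplus H_2(\Omega)=I\oplus I^*$. The two summands are isotropic and are paired by duality. Each lift of $K_d$ is spun from an arc with both ends on one boundary sphere, so it is null-homologous. Summing with $U$ adds $d$ copies of $\CPb$. Deleting the $d$ lifted projective planes leaves the subgroup of classes which meet each of them evenly. Hence there is an orthogonal splitting
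\[
\mathcal N=(I\oplus I^*)\oplus\mathcal N',\qquad\mathcal N'=\Lambda e\oplus\mathbf H(\Lambda^{k-1}),
\]
where $\mathbf H$ denotes a hyperbolic form and $e$ is twice an exceptional class. We have
\[
xe=-e,\qquad\lambda(e,e)=-4(1-x),\qquad\lambda(y,u)=y(1+x)\bar u
\]
whenever one of $y,u$ is in $I$ and the other is in $I^*$.

\begin{lemma}\label{lem:cancel}
Using moves, swaps, and multiplication by $\pm G$, any good $v$ can be changed so that $\alpha\equiv1\bmod\mathcal J$ and $\Nrd\alpha=1$.
\end{lemma}

\begin{proof}
\emph{Reduction mod $\mathcal J$.}
Setting $t=1$ and $x=\pm1$, and dividing by torsion, gives primitive isotropic vectors
\[
v_+\in\mathbf H(\Z^k),\qquad v_-\in\mathbf H(\Z^k)\oplus\Z e,\qquad\lambda(e,e)=-8 .
\]
Their hyperbolic coordinates agree mod $2$.

First make $|\alpha_+|$ positive and as small as possible. By $b$-moves, make each coordinate of $w_+$ smaller than $|\alpha_+|$ in absolute value. If one of them were nonzero, an $a$-move along an isotropic basis vector would decrease $|\alpha_+|$ while keeping it positive. So $w_+=0$, which forces $\beta_+=0$ and $\alpha_+=\pm1$.

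Next use moves in which $c=0$ and $u$ is an integer multiple of $(1-x)$ times a hyperbolic basis vector. These fix $v_+$. Make the odd number $|\alpha_-|$ as small as possible. The hyperbolic coordinates of $w_-$ are even and can be changed by multiples of $2\alpha_-$, so we can make them smaller than $|\alpha_-|$ in absolute value. Adding $\pm2$ times a nonzero one to $\alpha_-$ would decrease $|\alpha_-|$, so they all vanish. Now $w_-=\nu e$ and $\alpha_-\beta_-=4\nu^2$. Moves with $u=\ell e$ and $c=2\ell^2(1-x)$, $\ell\in\Z$, also fix $v_+$, and they add $\ell\alpha_-$ or $\ell\beta_-$ to $\nu$. Use them to minimize $|\nu|$. If $\nu\ne0$, then $|\alpha_-|$ and $|\beta_-|$ are both at least $2|\nu|$, so both equal $2|\nu|$. This is impossible because $\alpha_-$ is odd. So $\nu=\beta_-=0$ and $\alpha_-=\pm1$. Multiplying $v$ by $\pm1$ or $\pm x$ gives $\alpha\equiv1\bmod\mathcal J$. All later moves will preserve this.

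\step{Notation.}
Put $s=t+t^{-1}$ and $\theta=t-t^{-1}$. Let $R$ be the image of the central subring $\Z[s]$ in $A/(\sum t^i)$. It is an order in a product of number fields. The ring $A/(\sum t^i)$ is free over $R$ with basis $1,t$, and $s+2$ is a unit of $R$ because $d$ is odd. It follows that $I=\theta A$ is free of rank two over $R$, and that
\[
\mathcal J\cap\Z[s]=(s-2)\Z[s]=\theta^2\Z[s].
\]
An element $\alpha\in\Lambda$ acts on $I$ with determinant $\Nrd\alpha$ and adjugate $\alpha^\sharp$.

Write $w=y+z+w'\in I\oplus I^*\oplus\mathcal N'$, and consider the two elements of $I$
\[
p=\alpha^\sharp y,\qquad q=(\beta\theta)^\sharp y .
\]
The following $a$-moves change neither $y$ nor $\alpha\bmod\mathcal J$.
\begin{enumerate}
\item[(a)] The move with $u=0$ and $c=\kappa\theta$, where $\kappa\in\Z[s]$, replaces $p$ by $p+\kappa q$.
\item[(b)] The move with $u\in I^*$ and $c=0$ subtracts $p\bar u+\bar pu$ from $\Nrd\alpha$.
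\end{enumerate}
For (b), expand $\Nrd(\alpha-y(1+x)\bar u)$, using $\Nrd(1+x)=0$ and $\alpha^\sharp y(1+x)=p(1+x)$.

\step{Moves at one maximal ideal.}
Call a maximal ideal $\m\subset R$ \emph{split} if $s-2\notin\m$. At a non-split ideal $\Nrd\alpha\equiv1$. At a split ideal, with residue field $F$, the element $\theta$ is invertible. So $I$ and $I^*$ both reduce to a separable quadratic algebra $F^2$, and $\Lambda$ reduces to $\operatorname{End}(F^2)$. Any move can be performed at one split ideal while doing nothing at finitely many others and nothing mod $\mathcal J$. To do so, replace $(u,c)$ by $(\omega u,\omega^2c)$, choosing $\omega\in(s-2)\Z[s]$ by the Chinese remainder theorem.

Work at a split ideal. Since $v$ is good, the images of $\alpha$, $\beta$ and all the $\lambda(w,u)$ span $F^2$. The image of $\lambda(w,u)$ lies in $Fy$ when $u\in I^*$, and it equals $Fz$ when $u\in I$ is nonzero.
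\begin{enumerate}
\item[(c)] If $\alpha=0$ and $y=0$ at $\m$, then an $a$-move with $u\in\mathcal N'$ makes $\alpha\neq0$ at $\m$. Such a move does not change $y$.
\item[(d)] If $(\alpha,y)\ne0$ at $\m$, then $b$-moves make $(p,q)\neq0$ at $\m$, and in particular $y\neq0$.
\end{enumerate}
For (c), if $\beta\neq0$ take $u=0$ and $c=\theta$. If $\beta=0$, then some $\lambda(w',u)$ with $u\in\mathcal N'$ is nonzero, and we use that $u$. For (d), first arrange that $y\ne0$ by adding $\alpha u$ with $u\in I$. Then $p=q=0$ means that $\alpha$ and $\beta$ both have image in $Fy$. In that case some $\lambda(w,u)$, with $u\in\mathcal N'$ or $u\in I$, has image outside $Fy$. If $u\in I$, any nonzero $u$ will do, so we take $u\in\ker\alpha$. The resulting $b$-move fixes $y$ at $\m$ and makes $q\neq0$.

\step{Making $p$ unimodular.}
Choose a split ideal over each minimal prime of $R$. Applying (c), (d), (a) and (b) in turn, make $y$ and $\Nrd\alpha$ nonzero at each of these. Then $y$ vanishes at only finitely many maximal ideals. Apply (c) at those where $\alpha$ also vanishes, doing nothing at the other split ideals mentioned so far. Now $(\alpha,y)\neq0$ at every maximal ideal, and $\Nrd\alpha$ vanishes at only a finite set $\Sigma$ of maximal ideals, all split. Apply (d) at each ideal of $\Sigma$.

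Let $\mathfrak b$ be the intersection of the ideals in $\Sigma$. The $b$-moves with $u\in\alpha^\sharp\mathfrak bI$ and $c=0$ do nothing at $\Sigma$, and they add an arbitrary element of $(\Nrd\alpha)\mathfrak bI$ to $y$. The coordinates of $y$ together with the ideal $(\Nrd\alpha)\mathfrak b$ generate $R$. Since $R$ has dimension one, Bass's stable range theorem \cite{Bass} lets us make $y$ unimodular. Then $p\neq0$ at every maximal ideal outside $\Sigma$, and $(p,q)\ne0$ at those in $\Sigma$.

Next we make $p\wedge q\in\bigwedge^2I\cong R$ a non-zero-divisor. View $p$ as an element of $\Lambda$, and put $c_1=2p(1-x)\bar p$. Do the $b$-move with $u=\ell pe$ and $c=\ell^2c_1$, where $\ell$ is an integer divisible by the residue characteristics of $\Sigma$. This fixes $\alpha$, $y$ and $p$, and does nothing at $\Sigma$. The new $q$ is a quadratic polynomial in $\ell$ with leading coefficient
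\[
(c_1\theta)^\sharp p=-4\theta p\bar p\,p .
\]
Send $t$ to any $d$th root of unity other than $1$. Then $p$ becomes a nonzero complex number and $\theta$ a nonzero imaginary one. So this coefficient is independent of $p$ over $\R$, and $p\wedge q$ is a non-zero-divisor for large $\ell$.

Now $p+\kappa q$ is nonzero, for every $\kappa$, at all but the finitely many maximal ideals containing $p\wedge q$. At each of those, $\kappa\equiv0$ or $\kappa\equiv1$ works. So by (a) and the Chinese remainder theorem we can make $p$ unimodular.

\step{Conclusion.}
Write $p=\theta(p_1+p_2t)$, where $p_1,p_2$ generate the unit ideal of $R$. For $u=u_1+u_2t\in I^*$,
\[
p\bar u+\bar pu=\theta^2(p_2u_1-p_1u_2).
\]
This takes every value in $\theta^2\Z[s]=\mathcal J\cap\Z[s]$, which contains $\Nrd\alpha-1$. One move of type (b) therefore makes $\Nrd\alpha=1$.
\end{proof}

It remains to treat surfaces of higher genus and the twist spins. The latter also show that $\delta_P$ can tell apart two reducible projective planes.

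\begin{proof}[Proof of the Corollary]
(1) Take $S=\#_\ell P$, with $P$ as in the Main Theorem. It is topologically $(\#_\ell K_d)\#(\#_\ell U)$. Its double cover $X_1\#\cdots\#X_\ell$ is negative definite and has an invariant psc metric. Suppose that $S$ is smoothly reducible. By definiteness, it has an unknotted projective plane as a summand. As in the proof of Theorem A, we get an equivariant diffeomorphism $\Phi$ which acts by $-1$ on the torsion of $H^2$ and fixes a class of square $-1$. Modulo torsion, that class is a generator of some $H^2(X_i)$, say for $i=1$.

Consider a torsion orbit of structures $\s_1\#\cdots\#\s_\ell$ with $c_1^2=-\ell$ and $\s_1\in\mathcal S$. On this orbit, $\Phi^*$ changes the first component by a map $\s_0+\chi\mapsto\s_0-\chi$ of $\mathcal S$. Sum $f_\chi$ over the characters of $\pi_1(X_1)$. By Lemma \ref{lem:excision}, the result is $\delta_P(\s_1)$ up to a constant on each orbit. By Lemma \ref{lem:welldef}, $\delta_P$ is then symmetric about $\s_0$, which we have shown to be false.

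(2) Both knot groups are the quotient of the group of $J$ by the square of a meridian. This is dihedral of order $2d$, where $d=\det J$, so Theorem B gives the topological isotopy.

Write $\Sigma_2(J)=L=S^3/\mu_d$, with $\zeta\cdot(a,b)=(\zeta a,\zeta^jb)$. The double covers of $\tau^0J$ and $\tau^2J$ are obtained from $S^1\times L$ by surgery on a fixed circle $S^1\times\mathrm{pt}$. The two framings differ by one full rotation about the fixed axis. In particular both covers have invariant psc metrics, and so do their sums with $\CPb$.

View $S^1\times L$ as the double of $L\times[0,1]$, with $h$ the identity, $\hat h=1$ on one end, and $\hat h=\pm1$ on the other. This gives two Real spin$^c$ structures, which differ along the circle. Exactly one of them extends over a given surgery. Changing the framing exchanges them, since a full rotation lifts to $-1$ on spinors. Now apply Lemmas \ref{lem:excision} and \ref{lem:double}, as in the proof of \eqref{eq:formula}. For the sign $+1$ the $(-1)$-eigenspace is zero, so the invariant is constant. For the sign $-1$, equation \eqref{eq:sf} gives the invariant
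\[
k\longmapsto\mathrm{const}+\frac1d\sum_{\zeta\in\mu_d\setminus1}\frac{\zeta^k}{(1-\zeta)(1-\zeta^j)}\pmod2 .
\]
Its Fourier coefficients at $\zeta\neq1$ are units at a prime over $2$, so it is not constant. Hence the two projective planes are not smoothly equivalent.
\end{proof}

\end{document}
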